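# Hadwiger's conjecture for the topological bound, and its odd version up to lower-order terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\operatorname{top}(G)=\operatorname{ind}B(G)+2$ be the box-complex lower bound on the chromatic number. We prove that $\operatorname{top}(G)\ge t$ forces a $K_t$ minor, and an odd clique minor of order $t-O(t^{0.999})$. The best previous bound was $\lfloor t/2\rfloor+1$ in both cases. We also show that every Schrijver graph contains a totally odd subdivision of $K_\chi$, and that the total graph of a graph of maximum degree $\Delta\ge4$ has topological bound exactly $\Delta+1$.

## 1. Introduction

Graphs are finite and simple. The box complex $B_0(G)$ has two copies $v^+,v^-$ of each vertex $v$. Its faces are the sets $A^+\cup B^-$ with $A$ complete to $B$, where either set may be empty. The subcomplex $B(G)$ is generated by the faces with $A,B\ne\emptyset$. Exchanging signs is a free involution. The index $\operatorname{ind}$ of a free $\mathbb Z_2$-space is the least $d$ for which it maps equivariantly to $S^d$. The parameter
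$$\operatorname{top}(G):=\operatorname{ind}B(G)+2\le\chi(G)$$
is the strongest bound in the Matoušek–Ziegler hierarchy [MZ]. In particular, it dominates the Lovász and Dol'nikov–Kříž bounds.

A *$K_t$ model* consists of $t$ disjoint trees, called branch sets, every two of which are joined by an edge. It is an *odd $K_t$ minor* if the trees can be properly 2-coloured so that every two are joined by a monochromatic edge. A subdivision is *totally odd* if each edge is replaced by a path of odd length. A totally odd subdivision of $K_t$ gives an odd $K_t$ minor.

### Previous results

Simonyi and Zsbán [SZ] studied colouring conjectures with a topological bound in place of $\chi$.

* **Minors.** Simonyi and Tardos [ST] observed that $\operatorname{top}(G)\ge t$ forces a $K_{\lfloor t/2\rfloor+1}$ minor. Steiner [St] obtained a $K_t$ minor under the stronger hypothesis that the Dol'nikov–Kříž bound is at least $t$.
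* **Odd minors.** Simonyi and Zsbán asked for a linear bound. Steiner [St] obtained an odd $K_{\lfloor t/2\rfloor+1}$ minor, even when only the zig-zag number is assumed to be at least $t$.
* **Kneser and Schrijver graphs.** For fixed $t\ge5$, Simonyi and Zsbán found a totally odd $K_t$ subdivision in all sufficiently large $t$-chromatic Kneser and Schrijver graphs. Steiner removed the size assumption for odd minors. Echeverría et al. [E+] removed it for subdivisions in Kneser graphs.
* **Total graphs.** Simonyi and Zsbán proved $\operatorname{top}(T(G))\le\Delta(G)+2$, a relaxation of the Behzad–Vizing conjecture.

For $\chi$ itself, both the odd Hadwiger conjecture [KSSW] and Hadwiger's conjecture [O] have recently been disproved. The new linear bounds on $\chi$ [NS, Lin] have constants too large to improve the bounds above.

### New results

**Theorem 1.** If $\operatorname{top}(G)\ge t$, then $G$ has a $K_t$ minor.

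**Theorem 2.** Every graph with no odd $K_t$ minor satisfies $\operatorname{top}(G)\le t+O(t^{0.999})$. Equivalently, $\operatorname{top}(G)\ge t$ forces an odd clique minor of order $t-O(t^{0.999})$.

Complete graphs show that Theorem 1 is optimal and Theorem 2 is asymptotically optimal.

**Theorem 3.** For all $k\ge1$ and $n\ge2k$, the Schrijver graph $\mathrm{SG}(n,k)$ contains a totally odd subdivision of $K_{n-2k+2}$.

**Theorem 4.** If $\Delta(G)\ge4$, then $\operatorname{top}(T(G))=\Delta(G)+1$.

We do not remove the error term in Theorem 2, and we do not prove Theorems 1 and 2 for the zig-zag number.

## 2. Topological preliminaries

We use the following standard facts [MZ, Cs]. The parameter $\operatorname{top}$ is monotone under graph homomorphisms, $\operatorname{top}(K_t)=t$, and $B_0(G)$ is homotopy equivalent to the suspension of $B(G)$. Cohomology has integer coefficients unless stated otherwise.

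**Lemma 5.** Let $X$ be a finite free $\mathbb Z_2$-CW complex and let $d\ge1$. If $H^j(X)=0$ for all $j>d$, then $\operatorname{ind}X\le d$.

*Proof.* This is standard obstruction theory. Let $M$ be a $\mathbb Z[\mathbb Z_2]$-module, and let $M'$ be the kernel of the surjection $\mathbb Z[\mathbb Z_2]\otimes M\to M$. For $j>d$, universal coefficients give
$$H^j_{\mathbb Z_2}(X;\mathbb Z[\mathbb Z_2]\otimes M)=H^j(X;M)=0 .$$
So $H^j_{\mathbb Z_2}(X;M)$ embeds in $H^{j+1}_{\mathbb Z_2}(X;M')$. By descending induction on $j$, it vanishes for all $M$ and all $j>d$.

The $d$-skeleton of $X$ maps equivariantly to $S^d$. The obstructions to extending such a map lie in the groups $H^{j}_{\mathbb Z_2}(X;\pi_{j-1}(S^d))$ with $j>d$, so they vanish. ∎

Consequently, for $t\ge4$,
$$\operatorname{top}(G)\ge t\ \Longrightarrow\ \tilde H^j(B_0(G))\ne0\ \text{ for some } j\ge t-1. \tag{1}$$

For a metric space $S$ with a free involution, put $\gamma(S)=\operatorname{ind}S+1$, with $\gamma(\emptyset)=0$. Thus $\gamma(S)$ is the least $d$ for which there is an odd map $S\to\mathbb R^d\setminus\{0\}$. It has these standard properties.

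* It is monotone under equivariant maps, and it is at most $d+1$ on a $d$-dimensional complex.
* It is subadditive on unions of open invariant sets. On a disjoint union of such sets it equals the maximum of their values.
* If $Z\subseteq S$ is closed and invariant, then $\gamma(S)\le\gamma(Z)+\gamma(S\setminus Z)$.

## 3. Clique minors

Let $\Gamma$ be a bipartite graph with sides $P,Q$. Let $D(\Gamma)$ be the complex of all sets $A\cup B$ with $A\subseteq P$ complete to $B\subseteq Q$, where either set may be empty.

For $r\ge0$, call $\Gamma$ *$r$-large* if $\tilde H^j(D(\Gamma))\ne0$ for some $j\ge r-1$. Call it *$r$-minimal* if, in addition, no proper induced subgraph is $r$-large. Part (a) below is the deletion–link argument familiar from the regularity of edge ideals.

**Lemma 6.** Let $r\ge1$.

(a) If $\Gamma$ is $r$-minimal and $v\in P$, then $\Gamma_v:=\Gamma[(P-v)\cup N(v)]$ is $(r-1)$-large. The same holds with the sides exchanged.

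(b) If $\Gamma$ is $r$-large, then $|P|,|Q|\ge r$. If $\Gamma$ is $r$-minimal, its minimum degree is at least $r-1$.

(c) If $r\ge3$ and $\Gamma$ is $r$-large, then $\Gamma$ has a $K_r$ model in which every branch set contains an edge.

*Proof.* (a) The link of $v$ is $D(\Gamma_v)$. Use minimality and the exact sequence
$$\tilde H^{j-1}(D(\Gamma_v))\to\tilde H^j(D(\Gamma))\to\tilde H^j(D(\Gamma-v)).$$

(b) We may assume that $\Gamma$ is $r$-minimal. Both sides are nonempty, since $D(\Gamma)$ is not a simplex. Now apply (a) and induction.

(c) We use induction on $r$, and again assume that $\Gamma$ is $r$-minimal.

Let $r=3$, and take a longest path $v_0v_1v_2\dots$. The vertex $v_0$ has at least two neighbours, all on this path. If $\Gamma$ has no cycle of length at least 6, then $N(v_0)=\{v_1,v_3\}\subseteq N(v_2)$. Then $D(\Gamma_{v_0})$ is a cone with apex $v_2$, contradicting (a). So such a cycle exists, and we split it into three paths that each contain an edge.

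Let $r\ge4$, and take an edge $pq$ with $p\in P$. Let $\Gamma^*$ be the spanning subgraph consisting of the edges with an end in $N(p)\cup N(q)$. Put $\Gamma'=\Gamma^*-p-q$. Every face of $D(\Gamma)$ containing $p$ or $q$ belongs to $D(\Gamma^*)$. Hence
$$D(\Gamma)=D(\Gamma^*)\cup D(\Gamma-p-q),\qquad D(\Gamma^*)\cap D(\Gamma-p-q)=D(\Gamma').$$

Every face $A\cup B$ of $D(\Gamma^*)$ satisfies $B\subseteq N(p)$ or $A\subseteq N(q)$. So $D(\Gamma^*)$ is the union of the closed stars of $p$ and $q$. Their intersection consists of the faces satisfying both conditions, and is a cone with apex $p$. Therefore $D(\Gamma^*)$ is contractible.

Since $\Gamma-p-q$ is not $r$-large, the Mayer–Vietoris sequence shows that $\Gamma'$ is $(r-1)$-large. By induction, $\Gamma'$ has a $K_{r-1}$ model with an edge of $\Gamma'$ in each branch set. Each branch set therefore has a neighbour in $\{p,q\}$. Add $\{p,q\}$ as a new branch set. ∎

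For $P,Q\subseteq V=V(G)$, let $G(P,Q)$ be the bipartite graph on disjoint copies of $P$ and $Q$, with adjacency inherited from $G$. Then $D(G(V,V))=B_0(G)$.

**Lemma 7.** Suppose that $G(V,V)$ is $r$-large, where $r\ge2$. Then there are a clique $C$ with $|C|\le r-2$ and sets $P,Q\subseteq V\setminus C$ such that:

1. $C$ is complete to $Q$;
2. $G(P,Q)$ is $(r-|C|)$-large;
3. $|C|=r-2$ or $P\cap Q=\emptyset$.

*Proof.* The triple $(\emptyset,V,V)$ satisfies 1 and 2. Choose such a triple with $|C|\le r-2$ as large as possible, and with $G(P,Q)$ being $(r-|C|)$-minimal. Suppose that $|C|<r-2$ and $v\in P\cap Q$. By Lemma 6(a), the triple $(C+v,\,P-v,\,Q\cap N(v))$ contradicts this choice. ∎

**Proof of Theorem 1.** For $t\le3$ the claim follows from $\chi(G)\ge t$. Let $t\ge4$, and let $G$ be a counterexample with fewest vertices. By (1), Lemma 7 applies with $r=t$.

If $|C|\le t-3$, then $P\cap Q=\emptyset$, so $G(P,Q)$ is a subgraph of $G-C$. Lemma 6(c) gives a $K_{t-|C|}$ model in it whose branch sets all meet $Q$. Adding the vertices of $C$ gives a $K_t$ model.

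So $|C|=t-2$. By Lemma 6(b), $C$ has distinct common neighbours $q,q'$. A path from $q$ to $q'$ in $G-C$ would give a $K_t$ minor. Hence they lie in different components of $G-C$. Let $U$ be the component containing $q$.

Identify $q$ with $q'$ to obtain a graph $G'$. It arises from $G[C\cup U]$ and $G-U$ by gluing along a clique of size $t-1$, so it has no $K_t$ minor. The homomorphism $G\to G'$ gives $\operatorname{top}(G')\ge t$. This contradicts minimality. ∎

## 4. Odd clique minors

In this section $t$ is sufficiently large, $G$ has no odd $K_t$ minor, and $F$ denotes an induced subgraph of $G$. Write $\bar e(U)$ for the number of non-adjacent pairs in $U\subseteq V(G)$.

We first prove a cohomological bound for sets with few non-adjacent pairs. We then show that, after removing a part of the box complex of small index, the rest is controlled by such sets.

### 4.1. Near-cliques

**Lemma 8.** If $\bar e(U)\le3t^{1.3}$, then $|U|<3t$, and $H^j(B_0(G[U]))=0$ for all $j\ge t+10t^{0.9}$.

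*Proof.* Let $C,P,Q\subseteq U$ be disjoint, where $C$ is a clique complete to $Q$ and $|P|,|Q|\ge a$. We claim that $|C|+a<t+9t^{0.9}$.

At most $6t^{0.9}$ vertices of $U$ have more than $t^{0.4}$ non-neighbours in $U$. Delete them from $P$ and $Q$. Choose $Q'\subseteq Q$ of size $\max(0,\lfloor a-8t^{0.9}\rfloor)$.

For each $q\in Q'$ in turn, choose an unused vertex $p(q)\in P$ adjacent to $q$, and also adjacent to $p(q')$ for every earlier non-neighbour $q'$ of $q$. These requirements exclude at most $t^{0.4}+t^{0.8}$ of the at least $2t^{0.9}$ unused vertices, so the choice is possible.

Give $C\cup Q'$ colour 1 and the vertices $p(q)$ colour 2. The vertices of $C$ and the edges $qp(q)$ are the branch sets of an odd clique minor. So $|C|+|Q'|<t$, which proves the claim.

Taking $C=\emptyset$ gives $|U|<3t$. If $H^j(B_0(G[U]))\ne0$ with $j\ge1$, apply Lemma 7 to $G[U]$ with $r=j+1$. Either $j-1=|C|<t$, or Lemma 6(b) and the claim give $j+1<t+9t^{0.9}$. ∎

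### 4.2. Nested tree decompositions

Given a number $w$, say that a graph has *level $0$* if it has at most $w$ vertices. It has *level at most $i+1$* if it has a tree decomposition whose bags all induce graphs of level at most $i$.

We use four known results.

* **(A)** Cygan et al. [C+]. For every $k$, every graph has a tree decomposition with the following property. For each bag $W$ and each separation $(A,B)$ of the graph of order at most $k$, we have $|A\cap W|\le k$ or $|B\cap W|\le k$.
* **(B)** Geelen et al. [G+]. There is $h_0=t^{O(1)}$ with the following property. If a graph $G$ with no odd $K_t$ minor has a $K_h$ model with $h\ge h_0$, then there is a set $X$ with $|X|<8t$ such that the block of $G-X$ meeting all branch sets disjoint from $X$ is bipartite.
* **(C)** Gorsky, Seweryn and Wiederrecht [GSW]. There is $k=h^{O(1)}$ such that every $K_h$-minor-free graph is obtained by clique-sums from graphs of the following kind. After deleting at most $k$ apex vertices, the graph embeds in a surface of Euler genus at most $k$, apart from at most $k$ vortices of width at most $k$.
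* **(D)** Dujmović, Morin and Wood [DMW]. A graph as in (C), without its apex vertices, has a layering $V_0,V_1,\dots$ and a tree decomposition whose bags meet each layer in $O(k^2)$ vertices. Here a layering is a vertex partition in which each edge lies within a layer or joins consecutive layers.

The next lemma follows the ideas of [DHK] and [DJ+], while keeping all bounds polynomial.

**Lemma 9.** For some $w=t^{O(1)}$, the graph $G$ has level at most 4.

*Proof.* Put $h=\max(h_0,17t)$.

We first show that $K_h$-minor-free graphs have level at most 3. A graph as in (C), with apex set $A$, has a path decomposition with bags $A\cup V_i\cup V_{i+1}$. By (D), each of these bags induces a graph of treewidth $O(k^2)$. So graphs as in (C), and their subgraphs, have level at most 2. The clique-sums add one more level.

Now apply (A) to $G$ with $k=8t$. It suffices to show that $G[W]$ has level at most 3 for each bag $W$. We may assume that $G[W]$ contains a $K_h$ model. By (B), there are a set $X$ with $|X|<8t$ and a bipartite block $L$ of $G-X$ with $|L\cap W|>8t$.

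Any other block $L'$ of $G-X$ is separated from $L$ by a separation of $G$ of order at most $|X|+1\le8t$. Thus $|L'\cap W|\le8t$. As $L'$ ranges over all blocks, including isolated vertices, the sets $(L'\cup X)\cap W$ form a tree decomposition of $G[W]$. All its bags but one have at most $16t$ vertices.

The remaining bag is $X'\cup I\cup J$, where $|X'|<8t$ and $I,J$ are independent. It has a star decomposition with bags $X'\cup I$ and $X'\cup I\cup\{v\}$ for $v\in J$. Each of these induces a graph of treewidth at most $8t$. So the remaining bag has level at most 2. ∎

### 4.3. Certificates for small graphs

Let $\mathcal X(F,s)$ be the space of pairs $(\mu,\nu)$ of probability vectors on $V(F)$ such that all entries are at most $1/s$ and $\operatorname{supp}\mu$ is complete to $\operatorname{supp}\nu$. It is compact, and swapping $\mu$ and $\nu$ is a free involution.

An *$(f,a)$-certificate* for $(F,s)$ consists of:

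* a closed invariant set $Z\subseteq\mathcal X(F,s)$ with $\gamma(\mathcal X(F,s)\setminus Z)\le f$;
* a finite cover of $Z$ by relatively open invariant sets $O$, with each point in at most $f$ of them;
* for each $O$, a set $U_O\subseteq V(F)$ with $\bar e(U_O)\le t^{1.3}$ and $\mu(U_O)\ge a$ for all $(\mu,\nu)\in O$.

The next proof was prompted by the topological Figiel–Lindenstrauss–Milman theorem of Frick et al. [F+], who also use entropy to bound an index. We do not use their results.

**Lemma 10.** If $n=|V(F)|\le w$ and $s\ge t^{0.999}$, then $(F,s)$ has a $(t^{0.9},0.8)$-certificate.

*Proof.* Put $V=V(F)$ and
$$\eta=t^{-0.01},\qquad\delta=t^{-0.8},\qquad\Lambda=1+\log n=O(\log t),\qquad\xi=\eta^2/\Lambda .$$
Let $M$ be the adjacency matrix of the complement of $F$. Write $\operatorname{Ent}$ for entropy and $\operatorname{KL}$ for relative entropy, with natural logarithms. We use the standard inequalities
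$$\tfrac14\|\rho-\pi\|_1^2\le\|\sqrt\rho-\sqrt\pi\|_2^2\le\operatorname{KL}(\rho\|\pi),\qquad
\rho(S)\log\frac1{\pi(S)}\le\operatorname{KL}(\rho\|\pi)+\log2. \tag{2}$$

*Step 1: a maximum-entropy replacement.* For probability vectors $\mu,\pi$ on $V$, define
$$\varphi_\mu=M\mu+\delta\mathbf1,\qquad\lambda_\mu(\pi)=\max_v\frac{(M\pi)_v}{\varphi_\mu(v)},\qquad\Psi_\mu=\operatorname{Ent}-\lambda_\mu .$$
Let $\hat\mu$ be the maximiser of the strictly concave function $\Psi_\mu$. It has full support, since entropy has infinite slope at the boundary.

At $\hat\mu$, the derivative of $\operatorname{Ent}$ in the direction $\rho-\hat\mu$ equals $\operatorname{KL}(\rho\|\hat\mu)+\operatorname{Ent}\rho-\operatorname{Ent}\hat\mu$. By convexity, the corresponding one-sided derivative of $\lambda_\mu$ is at most $\lambda_\mu(\rho)-\lambda_\mu(\hat\mu)$. Hence
$$\operatorname{KL}(\rho\|\hat\mu)\le\Psi_\mu(\hat\mu)-\Psi_\mu(\rho). \tag{3}$$
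Taking $\rho=\mu$ and using $\lambda_\mu(\mu)\le1$ gives
$$\operatorname{KL}(\mu\|\hat\mu)+\lambda_\mu(\hat\mu)\le\operatorname{Ent}\hat\mu-\operatorname{Ent}\mu+1\le\Lambda. \tag{4}$$

Call $\mu$ and $\alpha$ *close* if $(1+\xi)^{-1}<\varphi_\alpha(v)/\varphi_\mu(v)<1+\xi$ for all $v$. In that case (3) and (4) give
$$\operatorname{KL}(\hat\alpha\|\hat\mu)+\operatorname{KL}(\hat\mu\|\hat\alpha)\le\lambda_\mu(\hat\alpha)-\lambda_\alpha(\hat\alpha)+\lambda_\alpha(\hat\mu)-\lambda_\mu(\hat\mu)\le2\xi\Lambda .$$
So close vectors satisfy $\|\sqrt{\hat\mu}-\sqrt{\hat\alpha}\|_2\le\eta$.

*Step 2: dimension reduction.* Let $m=\lceil20\Lambda/(\xi^2\delta)\rceil$, and let $\alpha$ be the empirical distribution of $m$ independent samples from $\mu$. By Bernstein's inequality, for each $v$,
$$\Pr\big(|(M\alpha)_v-(M\mu)_v|\ge\xi\varphi_\mu(v)/3\big)\le2e^{-m\xi^2\delta/20}<1/n .$$
Thus every $\mu$ is close to a member of the set $\mathcal A$ of all empirical distributions of $m$ samples. Note that $|\mathcal A|\le n^m$.

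The Johnson–Lindenstrauss lemma gives a linear map $R:\mathbb R^V\to\mathbb R^d$, with
$$d=O(m\log n)=O(t^{0.84}\log^4t),$$
that multiplies each distance between the points $\sqrt{\hat\alpha}$, $\alpha\in\mathcal A$, by a factor in $[1,2]$.

Closeness is an open condition. Choose a partition of unity $(u_\alpha)_{\alpha\in\mathcal A}$ on the probability simplex such that $u_\alpha(\mu)>0$ only if $\mu$ is close to $\alpha$. Define the continuous map
$$g(\mu)=\sum_\alpha u_\alpha(\mu)\,R\sqrt{\hat\alpha}.$$
By Step 1, $u_\alpha(\mu)>0$ implies $\|g(\mu)-R\sqrt{\hat\alpha}\|_2\le4\eta$.

Suppose that $\|g(\mu)-g(\mu')\|_2\le\eta$. Choose $\alpha,\alpha'$ with $u_\alpha(\mu)>0$ and $u_{\alpha'}(\mu')>0$. Then $\|\sqrt{\hat\alpha}-\sqrt{\hat\alpha'}\|_2\le9\eta$, so $\|\sqrt{\hat\mu}-\sqrt{\hat\mu'}\|_2\le11\eta$. By (2),
$$\|g(\mu)-g(\mu')\|_2\le\eta\ \Longrightarrow\ \|\hat\mu-\hat\mu'\|_1\le22\eta. \tag{5}$$

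Let $Z=\{(\mu,\nu)\in\mathcal X(F,s):g(\mu)=g(\nu)\}$. The odd map $g(\mu)-g(\nu)$ shows that $\gamma(\mathcal X(F,s)\setminus Z)\le d$.

*Step 3: a near-clique at each point of $Z$.* Fix $(\mu,\nu)\in Z$, and let $\kappa=\min(\hat\mu,\hat\nu)$ coordinatewise. By (5), $\kappa$ has total mass at least $1-11\eta$. By (4), $M\hat\mu\le\Lambda\varphi_\mu$ and $M\hat\nu\le\Lambda\varphi_\nu$. Since $\nu^{\mathsf T}M\mu=0$,
$$\kappa^{\mathsf T}M\kappa\le\hat\mu^{\mathsf T}M\hat\nu\le\Lambda(\nu^{\mathsf T}M\hat\mu+\delta)\le2\Lambda^2\delta .$$

Put $\theta=\eta/(4t)$ and $U=\{v:\kappa_v\ge\theta\}$. Form a random set $S\supseteq U$ by including each $v$ independently with probability $\min(1,\kappa_v/\theta)$. Then
$$\mathbb E\,\bar e(S)\le2\Lambda^2\delta/\theta^2=O(t^{1.22}\log^2t).$$
So with probability $1-o(1)$ we have $\bar e(S)\le t^{1.3}$, and hence $|S|<3t$ by Lemma 8. In particular, $\bar e(U)\le t^{1.3}$ and $|U|<3t$.

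Since $\operatorname{Var}|S|\le\mathbb E|S|$, Chebyshev's inequality also forces $\mathbb E|S|<4t$. Therefore $\kappa(V\setminus U)\le4t\theta=\eta$, and so $\hat\mu(V\setminus U)\le12\eta$. It follows that
$$\operatorname{Ent}\hat\mu\le\log2+\log(3t)+12\eta\log n=\log t+O(1).$$
As $\operatorname{Ent}\mu\ge\log s$, inequality (4) gives
$$\operatorname{KL}(\mu\|\hat\mu)\le0.001\log t+O(1)\quad\text{for every }(\mu,\nu)\in Z. \tag{6}$$

*Step 4: the cover.* Let $(\mu',\nu')\in Z$ satisfy $\|g(\mu')-g(\mu)\|_2\le\eta$. By (5), $\hat\mu'(V\setminus U)\le34\eta$. Applying (2) and (6) to $\mu'$ gives
$$\mu'(V\setminus U)\le\frac{0.001\log t+O(1)}{0.01\log t-O(1)}<0.2 .$$

The space $\mathbb R^d$ has an open cover by sets of diameter at most $\eta$ in which each point lies in at most $d+1$ sets. Pull it back by the invariant map $(\mu,\nu)\mapsto g(\mu)$ on $Z$, and take a finite subcover. To each nonempty member assign the set $U$ of one of its points. Since $d+1\le t^{0.9}$, this is the required certificate. ∎

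### 4.4. Gluing certificates

**Lemma 11.** Suppose that $F$ has a tree decomposition $(W_z)_{z\in T}$ such that each $(F[W_z],0.98s)$ has an $(f,a)$-certificate. Then $(F,s)$ has a $(2f+1,0.98a)$-certificate.

*Proof.* Make each bag a clique, obtaining a chordal graph $F^+$. Let $Y\subseteq\mathcal X(F,s)$ be the closed set of pairs whose two supports are both cliques of $F^+$. The two supports cannot both fail to be cliques, since $F^+$ has no induced 4-cycle. So $\mathcal X(F,s)\setminus Y$ consists of two disjoint open sets exchanged by the involution. Hence $\gamma(\mathcal X(F,s)\setminus Y)\le1$.

Root $T$ and give its edges length 1. For a vertex $v$, let $z(v)$ be the node nearest the root whose bag contains $v$, and let $h(v)$ be its depth.

For $(\mu,\nu)\in Y$, put $\omega=(\mu+\nu)/2$. Its support is a clique of $F^+$, so it lies in some bag $W_{z_0}$. All the nodes $z(v)$ with $v\in\operatorname{supp}\omega$ lie on the path from the root to $z_0$. Define
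$$h(\omega)=\max\Big\{\sum_vh(v)\rho_v:\ \rho\text{ a probability vector},\ \rho\le100\,\omega\Big\}.$$
This is the average depth of the deepest one percent of the mass, and it is continuous in $\omega$.

Let $\psi(\mu,\nu)$ be the point at depth $h(\omega)$ on that path. It lies between the root and the deepest $z(v)$ with $v\in\operatorname{supp}\omega$, so it does not depend on $z_0$. The map $\psi:Y\to T$ is invariant. It is continuous, because it is continuous on each of the finitely many closed sets $\{\operatorname{supp}\omega\subseteq W_{z_0}\}$.

For a node $z$, let $Y_z\subseteq Y$ be the open set on which $\psi$ is at distance less than 1 from $z$. These sets cover $Y$. Those indexed by one colour class of the tree $T$ are pairwise disjoint.

The vertices with $h(v)>\lfloor h(\omega)\rfloor$ have $\omega$-mass less than $0.01$, by the definition of $h(\omega)$. If $(\mu,\nu)\in Y_z$, then every other vertex $v$ of the support lies in $W_z$, because $z$ lies between $z(v)$ and $z_0$. Thus $\mu(W_z),\nu(W_z)\ge0.98$. Conditioning on $W_z$ therefore gives a continuous equivariant map
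$$r_z:Y_z\to\mathcal X_z:=\mathcal X(F[W_z],0.98s).$$

Let $Z_z\subseteq\mathcal X_z$ be the closed set of the given certificate, and put
$$Z=Y\setminus\bigcup_zr_z^{-1}(\mathcal X_z\setminus Z_z).$$
This set is closed and invariant. Grouping the nodes by colour gives $\gamma(Y\setminus Z)\le2f$. Hence $\gamma(\mathcal X(F,s)\setminus Z)\le2f+1$.

Each $r_z$ maps $Z\cap Y_z$ into $Z_z$. Pull back the covers of the sets $Z_z$, keeping the sets $U_O$. Each point of $Z$ lies in at most $2f$ members, and each corresponding $U_O$ has $\mu$-mass at least $0.98a$. ∎

### 4.5. Proof of Theorem 2

Put $s=\lceil2t^{0.999}\rceil$. Apply Lemma 9, Lemma 10, and then Lemma 11 four times. Since $0.8\cdot0.98^4>0.7$, we obtain an $(f,0.7)$-certificate for $(G,s)$ with $f=O(t^{0.9})$. Let $Z$ be its closed set.

*From $B_0(G)$ to $\mathcal X(G,s)$.* Realise $B_0(G)$ as the set of $x\in\mathbb R^{V(G)}$ with $\|x\|_1=1$ whose positive and negative parts $x^+,x^-$ have supports complete to each other.

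The points at which both supports have size less than $s$ form a subcomplex with $\gamma\le2s$. In its complement, the points with exactly one support of size less than $s$ form a closed set with $\gamma\le1$.

At each remaining point, cap the entries of $x^+$ at the $s$-th largest entry and normalise, and do the same for $x^-$. This is a continuous equivariant map to $\mathcal X(G,s)$. Therefore
$$\gamma(B_0(G))\le2s+1+f+\gamma(Z). \tag{7}$$

*Bounding $\gamma(Z)$.* Take an invariant partition of unity $b=(b_O)$ subordinate to the cover of $Z$. It maps $Z$ into the complex $\mathcal N$ of probability vectors, indexed by the cover, with at most $f$ nonzero entries. Note that $\dim\mathcal N<f$. On $\mathcal N$ define the linear functions
$$c_v(b)=\sum_{O:\,v\in U_O}b_O .$$

Subdivide $\mathcal N$ so that each set $\{c_v\ge2/3\}$ is a subcomplex. For a simplex $\sigma$ of the subdivision, let $U_\sigma=\{v:c_v\ge2/3\text{ on }\sigma\}$.

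Fix $b\in\sigma$. For any two vertices of $U_\sigma$, the sets $U_O$ containing both have total weight at least $1/3$. Hence
$$\bar e(U_\sigma)\le3\sum_Ob_O\,\bar e(U_O)\le3t^{1.3}.$$

Consider the finite free $\mathbb Z_2$-complex
$$E=\bigcup_\sigma\ \sigma\times B_0(G[U_\sigma]),$$
with the involution acting on the second factor. Let $E_i$ be its part over the $i$-skeleton of $\mathcal N$. Since $U_\sigma$ can only grow on passing to a face of $\sigma$,
$$H^j(E_i,E_{i-1})=\bigoplus_{\dim\sigma=i}H^{j-i}(B_0(G[U_\sigma])).$$
By Lemma 8, $H^j(E)=0$ for $j\ge f+t+10t^{0.9}$. By Lemma 5, $\gamma(E)\le t+O(t^{0.9})$.

For $(\mu,\nu)\in Z$, put $b=b(\mu,\nu)$ and
$$y_v=(\mu_v-\nu_v)\max\big(0,\,c_v(b)-\tfrac23\big).$$
We have $\sum_v\mu_vc_v(b)=\sum_Ob_O\,\mu(U_O)\ge0.7$, and the two supports are disjoint, so $y\ne0$. The support of $y$ lies in $U_\sigma$, where $\sigma$ is the smallest simplex containing $b$. Thus $(\mu,\nu)\mapsto(b,\,y/\|y\|_1)$ is a continuous equivariant map $Z\to E$.

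Hence $\gamma(Z)\le t+O(t^{0.9})$. Since $B(G)\subseteq B_0(G)$, inequality (7) gives
$$\operatorname{top}(G)\le\gamma(B_0(G))+1\le t+O(t^{0.999}).\qquad∎$$

## 5. Schrijver graphs

The vertices of $\mathrm{SG}(n,k)$ are the *stable* $k$-subsets of $[n]$, meaning those with no two cyclically consecutive elements. Two vertices are adjacent when they are disjoint. The chromatic number is $n-2k+2$ [Sch].

The paths of the first kind below come from Steiner's construction [St]. Labelling paths by pairs of elements is an idea of [E+].

**Proof of Theorem 3.** Put $r=n-2k$. If $k=1$ or $r\le1$, the graph is complete or an odd cycle. If $r=2$, use the theorem of Zang [Z] and Thomassen [T] that every 4-chromatic graph contains a totally odd $K_4$ subdivision. So assume $r\ge3$.

**The case $k=2$.** Take the branch vertices $\{i,i+2\}$ for $1\le i\le n-2$. The only non-adjacent pairs are $\{i-2,i\}$ and $\{i,i+2\}$ with $3\le i\le n-2$. Join them by the path
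$$\{i-2,i\},\quad\{i-1,i+2\},\quad\{\max(i-3,1),\,i+1\},\quad\{i,i+2\}.$$
The second vertices have difference 3 and avoid 1. The third vertices have difference 4 or equal $\{1,4\}$. So all the internal vertices are stable, distinct, and different from the branch vertices.

**The case $k\ge3$.** Take the $r+2$ branch vertices
$$Y=\{1,3,\dots,2k-1\},\qquad X_a=\{2,4,\dots,2k-2\}\cup\{a\}\quad(2k\le a\le n).$$
The vertex $Y$ is adjacent to every $X_a$. For $1\le j\le m$, define the $m$-sets
$$A_j=\{1,3,\dots,2j-1\}\cup\{2j+2,2j+4,\dots,2m\},$$
$$B_j=\{2,4,\dots,2j-2\}\cup\{2j+1,2j+3,\dots,2m+1\}.$$
Consecutive sets in the sequence $A_m,B_m,A_{m-1},B_{m-1},\dots,A_1,B_1$ are disjoint. The first and last sets contain only odd numbers.

Let $\beta$ be a singleton in $[2k+1,n]$ (*first kind*) or a pair of non-consecutive elements of $[2k,n]$ (*second kind*). Put $m=k-|\beta|$, and let $\beta^-$ be $\beta$ shifted down by 1. Then
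$$P_\beta:\quad A_m\cup\beta^-,\ B_m\cup\beta,\ A_{m-1}\cup\beta^-,\ \dots,\ A_1\cup\beta^-,\ B_1\cup\beta$$
is a path of odd length in $\mathrm{SG}(n,k)$. Its first vertex is adjacent to $X_c$ when $c+1\notin\beta$. Its last vertex is adjacent to $X_c$ when $c\notin\beta$.

*The paths are disjoint and avoid the branch vertices.* A vertex on a path of the first kind has exactly one element in $[2k,n]$ and contains exactly one of $1$ and $2k-1$. A vertex on a path of the second kind either has two elements in $[2k,n]$, or has one and contains both $1$ and $2k-1$. No branch vertex has any of these forms. Once the kind is known, the largest $|\beta|$ elements of the vertex form $\beta^-$ if it contains 1, and $\beta$ otherwise. So each vertex determines its path.

*Assigning the paths.* For $a<b$, the path $P_\beta$ extends to an odd $X_a$–$X_b$ path whenever $\beta$ avoids $\{a+1,b\}$ or avoids $\{a,b+1\}$.

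If $b=a+1$, use $\beta=\{b\}$. Otherwise, let $\beta$ be the successor of $\{a,b\}$ in the cyclic lexicographic order of the pairs of the second kind. There are three cases.

* If $b<n$, then $\beta=\{a,b+1\}$, which avoids $\{a+1,b\}$.
* If $b=n$ and $a\le n-3$, then $\beta=\{a+1,a+3\}$, which avoids $\{a,b+1\}$.
* If $(a,b)=(n-2,n)$, then $\beta=\{2k,2k+2\}$. This avoids $\{a,b+1\}$ when $r=3$, and avoids $\{a+1,b\}$ when $r\ge4$.

Different pairs receive different sets $\beta$, so we obtain the required subdivision. ∎

## 6. Total graphs

The total graph $T=T(G)$ has vertex set $V(G)\cup E(G)$. Two elements are adjacent when they are adjacent or incident in $G$.

**Proof of Theorem 4.** Write $\Delta=\Delta(G)$. A vertex of maximum degree and its edges form a clique, so $\operatorname{top}(T)\ge\Delta+1$.

Suppose that $\operatorname{top}(T)\ge\Delta+2$. By (1), some $T(P,Q)$ is $(\Delta+2)$-minimal. Fix any $x\in P$. Apply Lemma 6(a) three times on the side $P$, starting with $x$ and passing to a minimal induced subgraph between applications. By Lemma 6(b), we obtain distinct elements $x,y,z$ with at least $\Delta-1\ge3$ common neighbours in $T$.

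Represent each vertex $v$ of $G$ by the pair $\{v,\infty\}$. All elements of $T$ are now pairs, and adjacent elements intersect.

Suppose that two of $x,y,z$ are disjoint, say $ab$ and $cd$. After relabelling, three of the common neighbours are $ac$, $ad$ and $bd$. The only other pairs meeting all three are $ab$ and $cd$, which leaves no possibility for the third of $x,y,z$.

So $x,y,z$ intersect pairwise. They do not form a triangle, since no further pair meets all three sides of a triangle. Hence they share a point $c$, and every common neighbour contains $c$.

Thus at least $\Delta+2$ elements of $T$ contain $c$. This forces $c=\infty$, so $x\in V(G)$. We conclude that $P\subseteq V(G)$, and symmetrically $Q\subseteq V(G)$. But $T(P,Q)$ has minimum degree at least $\Delta+1$ by Lemma 6(b), a contradiction. ∎
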